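\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
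\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tS}{\tilde S}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}

\title[A global Torelli theorem for log Calabi--Yau pairs]
{A global Torelli theorem for log Calabi--Yau pairs of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Torelli theorem of Gross, Hacking and Keel from surfaces to log
Calabi--Yau pairs of any dimension that deform to a pair with a toric model
and whose strata of dimension $k\ge3$ have $h^{k-1,1}=0$. No genericity is
assumed. Without the condition on Hodge numbers the theorem fails for
threefolds, even if the whole mixed Hodge structure is used; this disproves a
conjecture formulated by Lutz.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

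All varieties are complex. Families are taken over analytic spaces.

\begin{definition}
A \emph{log Calabi--Yau pair}, or just \emph{pair}, is a smooth projective
variety $Y$ of dimension $n\ge2$ with a reduced simple normal crossing (snc)
divisor $D\in|-K_Y|$ that has a zero-dimensional stratum. Here the
\emph{strata} are $Y$ and the connected components of intersections of
components of $D$. Strata of dimension $0$, $1$, $2$ are called
\emph{vertices}, \emph{edges}, \emph{faces}. For a stratum $V$, let
$\partial V$ be the union of the smaller strata in $V$, and
$V^\circ=V\setminus\partial V$. We write $U=Y\setminus D$, and often denote the
pair by $Y$ alone.
\end{definition}

For $n=2$ these are the Looijenga pairs \cite{L81} with snc boundary. Gross,
Hacking and Keel proved the global Torelli theorem for them
\cite[Theorem~1.8]{GHK}, as Friedman had conjectured; see also \cite{F15}. In
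higher dimension the closest result is due to Lutz \cite{Lu}. He treats
threefolds with a toric model and $H^3(Y,\bZ)=0$, and compares two \emph{very
general} members of a family. He also puts forward, as an optimistic
conjecture, that two fibres of any family of log Calabi--Yau pairs are
isomorphic whenever parallel transport identifies the mixed Hodge structures on
$H^n(U,\bZ)$ \cite[Conjecture~1.1]{Lu}.

Here we prove a Torelli theorem that holds in every dimension and for all
members of a family (Theorem~\ref{torelli}). We then show that the conjecture
fails for threefolds with a toric model, in two different ways
(Theorem~\ref{sharp}). We begin with the class of pairs to be studied.

\begin{definition}\label{blowups}
Let $X$ be a pair and $V\ne X$ a stratum.
\begin{enumerate}
\item A \emph{toric blowup} is the blowup of $V$, with the reduced preimage of
$\partial X$ as boundary.
\item An \emph{interior blowup} is the blowup of a smooth connected divisor
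$Z\subset V$ such that $Z+\partial V$ is reduced snc, with the strict transform
of $\partial X$ as boundary.
\end{enumerate}
Both produce pairs. A pair \emph{has a toric model} if some iterated toric
blowup of it is obtained from a smooth projective toric variety, with its toric
boundary, by toric and interior blowups in any order.
\end{definition}

\begin{definition}
A pair is \emph{of Tate type} if $h^{k-1,1}(V)=0$ for every stratum $V$ of
dimension $k\ge3$.
\end{definition}

This condition is deformation invariant. It is empty for $n=2$, and for $n=3$
it says that $b_3(Y)=0$. A pair with a toric model is of Tate type exactly when
the positive-dimensional strata of the centres $Z$ have geometric genus zero
(Lemma~\ref{tate}). An example is the blowup of a toric variety along the
closures of general translates of subtori of codimension one in boundary
divisors, as in the construction of cluster varieties in \cite{GHKb}.

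Next we define periods. An \emph{orientation} of a stratum $V$ is a generator
$\Omega_V$ of $H^0(K_V+\partial V)$ whose residues at the vertices are $\pm1$.
Fix one for each stratum, with $\Omega_x=1$ for a vertex $x$. For
$V'\subset V$ of codimension one, define $\epsilon(V,V')=\pm1$ by
$\Res_{V'}\Omega_V=\epsilon(V,V')\Omega_{V'}$. Each face $S$ is a Looijenga
pair, and its orientation identifies $\Pic^0(\partial S)$ with $\Gm$; see
\eqref{explicit}.

\begin{definition}\label{perioddef}
Let $\cE$ be the set of edges, and define
\[
\delta\colon P_Y:=\bigoplus_{S\text{ face}}\Pic(S)\longrightarrow\bZ^{\cE},
\qquad \delta(L)_C=\sum_{S\supset C}\epsilon(S,C)\,(L_S\cdot C).
\]
Put $D^\perp=\ker\delta$ and $N'=\coker\delta$. A \emph{marking} $p$ is a choice
of a point $p_C\in C^\circ$ on each edge. The \emph{marked period point}
$\phi_{Y,p}\in\Hom(P_Y,\Gm)$ is given on $L\in\Pic(S)$ by
\[
\phi_{Y,p}(L)=L|_{\partial S}\otimes
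\cO_{\partial S}\Big(-\sum_{C\subset S}(L\cdot C)p_C\Big)
\in\Pic^0(\partial S)=\Gm .
\]
Its restriction $\phi_Y$ to $D^\perp$ does not depend on $p$, and is the
\emph{period point}.
\end{definition}

\begin{definition}
A \emph{family} is a smooth proper morphism with a relative snc divisor whose
fibres are pairs. A \emph{parallel transport} $\mu$ from $Y_1$ to $Y_2$ is
given by a finite chain of paths in families, joined by isomorphisms of pairs.
It matches each stratum $V_1$ of $Y_1$ with a stratum $V_2$ of $Y_2$, which we
orient by transport. It induces isomorphisms $\Pic(V_1)\to\Pic(V_2)$ and
$H^*(U_1,\bZ)\to H^*(U_2,\bZ)$. An isomorphism of pairs $f\colon Y_2\to Y_1$
\emph{induces} $\mu$ if, for every stratum, $f(V_2)=V_1$ and $f^*=\mu$ on
$\Pic(V_1)$.
\end{definition}

\begin{theorem}[Torelli theorem]\label{torelli}
Let $(Y_1,D_1)$ be a pair of Tate type, of any dimension, that is deformation
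equivalent to a pair with a toric model. Let $\mu$ be a parallel transport from
$(Y_1,D_1)$ to $(Y_2,D_2)$.

\textbf{Global Torelli:} An isomorphism $f\colon(Y_2,D_2)\to(Y_1,D_1)$ inducing
$\mu$ exists if and only if
\begin{enumerate}
\item $\mu(A)$ is ample for some ample class $A\in\Pic(Y_1)$, and
\item $\phi_{Y_2}\circ\mu=\phi_{Y_1}$.
\end{enumerate}
In that case $\Hom(N',\Gm)$ acts simply transitively on the set of such $f$.

\textbf{Weak Torelli:} Condition \textup{(2)} holds if and only if $Y_1$ and
$Y_2$ are the central fibres of two families over a disc which are related by a
bimeromorphic map that restricts, on all other fibres, to isomorphisms inducing
$\mu$. This map can be taken to be an isomorphism in codimension one.

Condition \textup{(2)} holds whenever
$\mu\colon H^n(U_1,\bZ)\to H^n(U_2,\bZ)$ is an isomorphism of mixed Hodge
structures.
\end{theorem}

\begin{remark}
For $n=2$ every pair has a toric model \cite[Lemma~1.3]{GHK}, and $D^\perp$,
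$N'$, $\phi_Y$ are the objects defined in \cite{GHK}. The first two conditions
of \cite[Theorem~1.8]{GHK} characterize parallel transports
(\cite[Theorem~5.15]{GHK}, \cite[\S5]{F15}), and the third then amounts to our
condition (1). So their global Torelli theorem is the case $n=2$ of
Theorem~\ref{torelli}. The formulation by parallel transport and an ample class
follows the hyperk\"ahler case \cite{V13,Ma11}.
\end{remark}

For surfaces, condition (2) alone implies that the pairs are abstractly
isomorphic, because $\mu$ can be corrected by the Weyl group. Lutz expected the
same for his threefolds. In fact neither condition (1) nor the Tate hypothesis
can be omitted, even for this weaker conclusion.

\begin{theorem}\label{sharp}
In each of the following cases there are non-isomorphic three-dimensional pairs
$Y_1,Y_2$ with toric models, and a parallel transport $\mu$ between them that is
an isomorphism of mixed Hodge structures on $H^3(U,\bZ)$.
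\begin{enumerate}
\item[(a)] $b_3(Y_i)=0$.
\item[(b)] $b_3(Y_i)=2$ and $\mu$ takes an ample class to an ample class. Here
the pairs are not even isomorphic in codimension one.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether the toric model hypothesis can be removed from
Theorem~\ref{torelli}. It is not used in \S\ref{periods} or \S\ref{limits}.
\end{remark}

The global statement is proved in \S\ref{global}, by induction on the number of
blowups. That marked periods locate the blown-up points on the edges is the
idea of \cite{GHK}, used for threefolds in \cite{Lu}. The Tate condition then
determines the whole centre. The difficulty is that a special member of the
deformation class need not be a blowup. As Burns and Rapoport did for K3
surfaces \cite{BR75}, we reach it as a limit. However, the theorem of Matsusaka
and Mumford on limits of isomorphisms \cite{MM64} excludes ruled varieties, and
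so does not apply. Our substitute, Theorem~\ref{special}, holds for all marked
pairs. The examples are in \S\ref{examples}.

\section{Periods}\label{periods}

Let $V$ be a stratum of a pair. Then $K_V+\partial V\sim0$ by adjunction.
Moreover $V$ contains a vertex \cite[Theorem~4.40]{K13} and is rationally
connected \cite[Proposition~19]{KX16}. Hence
\begin{equation}\label{vanish}
H^i(V,\cO_V)=H^0(V,\Omega^i_V)=0\ \ (i>0),\qquad \Pic(V)=H^2(V,\bZ).
\end{equation}
If $\dim V\ge2$ then $H^1(\cO_V(-\partial V))=H^1(K_V)=0$, so $\partial V$ is
connected. By induction, the union of the edges of $V$ is connected. Each edge
is a $\bP^1$ with two vertices, so the residue theorem shows that orientations
exist. Also, by \eqref{vanish}, line bundles on a fibre extend over any family
whose base is a ball. In particular such families are locally projective.

On an edge $C$ choose a coordinate $z$ with $\Omega_C=dz/z$. Scaling $z$ makes
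$C^\circ$ a $\Gm$-torsor. Given a face $S$ and $L\in\Pic(S)$, choose for each
edge $C\subset S$ a rational section $s_{S,C}$ of $L|_C$ with divisor
$(L\cdot C)p_C$. The identification $\Pic^0(\partial S)=\Gm$ is the one for
which
\begin{equation}\label{explicit}
\phi_{Y,p}(L)=\prod_{x\in C\subset S}s_{S,C}(x)^{\epsilon(S,C)\epsilon(C,x)},
\end{equation}
where $x$ runs over vertices. Each vertex and each edge occurs twice, with
opposite signs. So the product is a number, independent of the choice of
sections. Moving $p_C$ to $\lambda_Cp_C$ multiplies $s_{S,C}$ by
$\big((z-\lambda_Cp_C)/(z-p_C)\big)^{L\cdot C}$. Therefore
\begin{equation}\label{change}
\phi_{Y,\lambda p}=\phi_{Y,p}\cdot(\lambda\circ\delta)
\qquad\text{for }\lambda\in\Gm^{\cE}=\Hom(\bZ^{\cE},\Gm).
\end{equation}
Thus every extension of $\phi_Y$ to $P_Y$ is a marked period point, and the
markings that give it form a torsor under $\Hom(N',\Gm)$.

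Let $G(Y)$ be the group of automorphisms of $Y$ that preserve every stratum and
act trivially on its Picard group. It fixes an ample class, so it is an
algebraic group.

\begin{lemma}\label{rigid}
A section of $T_Y(-\log D)$ that induces the zero vector field on every edge is
zero. The action on the edges gives an injective homomorphism
$G(Y)\to\Hom(N',\Gm)$.
\end{lemma}

\begin{proof}
Such a vector field is tangent to every stratum. Let $V$ have dimension
$k\ge2$. If the field vanishes along $\partial V$, its restriction to $V$ lies
in $H^0(T_V(-\partial V))=H^0(\Omega^{k-1}_V)=0$. The first claim follows by
induction on $k$.

An element of $G(Y)$ takes a marking to one with the same marked period point,
so it acts through $\Hom(N',\Gm)$ by \eqref{change}. The kernel is finite by the
first claim. It acts trivially on the tangent space at a vertex, hence is
trivial.
\end{proof}

We now relate $\phi_Y$ to Hodge theory; for $n=2$ and $n=3$ see
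\cite[\S3]{F15} and \cite{Lu}. For $\cF=\bZ$ or $\cO$, consider the complex with
$\bigoplus_{\dim V=n-a}\cF_V$ in degree $a$, whose differential $\delta$ is
restriction with the signs $\epsilon$. It resolves the extension by zero of
$\bZ_U$ in the first case, and $\cO_Y(-D)$ in the second. The first complex
gives the weight spectral sequence
\[
E_1^{a,b}=\bigoplus_{\dim V=n-a}H^b(V,\bZ)\Longrightarrow H_c^{a+b}(U,\bZ).
\]
By a theorem of Gillet and Soul\'e \cite[Theorem~3]{GS96}, this sequence from
$E_2$ on, and the resulting filtration $W$ on $H^*_c(U,\bZ)$, depend only on
$U$.

The row $b=1$ vanishes, $E_2^{n-1,2}=N'$, and $E_2^{n,0}=\bZ$ because the graph
of edges is connected. Let $\gamma\in H^n_c(U,\bZ)$ be the image of
$1\in E_2^{n,0}$. Then
\[
\Lambda:=W_2H^n_c(U,\bZ)/\bZ\gamma=E_\infty^{n-2,2}
\]
is a quotient of $D^\perp$. The second complex and \eqref{vanish} give
$H^n(\cO_Y(-D))=\bC$, by summing over the vertices. We obtain a map
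\[
I\colon H^n_c(U,\bZ)\to H^n(\cO_Y(-D))=\bC,\qquad I(\gamma)=1 .
\]
By Serre duality, $I$ is a nonzero multiple of the pairing with
$[\Omega_Y]\in H^n(U,\bC)$.

\begin{lemma}\label{hodge}
Suppose $c\in W_2H^n_c(U,\bZ)$ and $L\in D^\perp$ have the same image in
$\Lambda$. Then $\phi_Y(L)=\exp(\pm2\pi iI(c))$, with a sign depending only on
conventions. Consequently a parallel transport satisfies condition
\textup{(2)} if and only if it preserves $I$ modulo $\bZ$ on
$W_2H^n_c(U,\bZ)$. This is the case if it preserves $F^nH^n(U,\bC)$.
\end{lemma}

\begin{proof}
Represent $c$ by a \v Cech cocycle $(a,b,m)$, consisting of integral cochains
of degrees $2,1,0$ on the faces, edges and vertices, with $a$ representing
$c_1(L)$. By \eqref{vanish}, $a=du$ for a holomorphic $1$-cochain $u$. The
functions $\exp(2\pi iu)$ are transition functions for the $L_S$. On an edge
$C$, the cochain $\delta u\pm b$ is a cocycle, hence equals $dw$ for a
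holomorphic $0$-cochain $w$. Then $\exp(\pm2\pi iw)$ trivializes
$\bigotimes_SL_S^{\epsilon(S,C)}|_C$. Since $\delta(L)=0$, so does
$\prod_Ss_{S,C}^{\epsilon(S,C)}$, and the two trivializations differ by a
constant.

Subtracting the coboundary of $(u,\pm w)$ from $(a,b,m)$ leaves $m\pm\delta w$
on the vertices. Thus $I(c)\equiv\pm\sum_x(\delta w)(x)$ modulo $\bZ$.
Exponentiating and comparing with \eqref{explicit} gives the formula. For the
last assertion, $F^nH^n(U,\bC)$ is spanned by $\Omega_Y$, and parallel transport
preserves $\gamma$.
\end{proof}

Deformations of a pair are unobstructed \cite{I15}. We represent the Kuranishi
space $\Def(Y)$ of the pair by a small ball. Its tangent space is
\[
H^1(T_Y(-\log D))\cong H^1(\Omega^{n-1}_Y(\log D))
=\operatorname{Gr}_F^{n-1}H^n(U,\bC).
\]
The dimension of this space is constant in families. Hence the Kuranishi family
is also a Kuranishi family for each of its fibres.

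\begin{proposition}\label{local}
If $Y$ is of Tate type, the period map $\Def(Y)\to\Hom(\Lambda,\Gm)$ is a local
isomorphism.
\end{proposition}

\begin{proof}
Write $H=H^n_c(U,\bC)$. For $k\ge3$, $\operatorname{Gr}^W_kH$ is a subquotient
of $\bigoplus_{\dim V=k}H^k(V)$. It has no part of type $(0,k)$ or $(1,k-1)$, so
it lies in $F^2$. On the other hand $W_2H$ has only the types $(0,0)$ and
$(1,1)$. Thus $H=W_2H\oplus F^2H$.

View $I$ as a holomorphic function on $\Def(Y)$ with values in
$H^*=H^n(U,\bC)$. Its derivative takes values in $F^{n-1}$, and modulo $F^n$ it
is contraction with the volume form, which is the isomorphism displayed above.
Now $F^{n-1}$ is the annihilator of $F^2H$, and $I(\gamma)=1$. So the derivative
is an isomorphism onto the annihilator of $F^2H+\bC\gamma$, which is
$\Hom(\Lambda,\bC)$. Apply Lemma~\ref{hodge}.
\end{proof}

Given two families over a ball $B$, a parallel transport $\mu$ between their
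central fibres determines one between the fibres over each $b\in B$. We denote
it by $\mu_b$. A \emph{marked family} is a family with a holomorphically varying
marking.

\begin{corollary}\label{samebase}
Let $Y_1,Y_2$ be marked pairs of Tate type, and suppose $\mu$ preserves the
marked period points. Then their Kuranishi families can be realized as marked
families over one ball $B$ so that every $\mu_b$ preserves the marked period
points.
\end{corollary}

\begin{proof}
Identify the bases by their period maps and extend both markings arbitrarily.
The ratio of the marked period points is a holomorphic map
$B\to\Hom(P_Y/D^\perp,\Gm)$ with value $1$ at the origin. After shrinking $B$,
it lifts to a map $B\to\Gm^{\cE}$ with value $1$ at the origin. Use this to
correct one marking, by \eqref{change}.
\end{proof}

\section{Limits of isomorphisms}\label{limits}

In this section the pairs are arbitrary. Let $\Delta$ be a disc with coordinate
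$t$, which we shrink as needed.

\begin{theorem}\label{special}
Let $(\cY_i,\cD_i)\to\Delta$, $i=1,2$, be marked families with central fibres
$Y_i$. Let $g\colon\cY_2\dashrightarrow\cY_1$ be a bimeromorphic map over
$\Delta$ that is an isomorphism of marked families over $\Delta\setminus0$.
Then $g$ is an isomorphism in codimension one. If the induced identification
$\Pic(Y_1)=\Pic(Y_2)$ matches two ample classes, then $g$ is an isomorphism.
\end{theorem}

The markings are needed, as translation of a toric pair by a one-parameter
subgroup shows. We will use the following fact
(\cite[Lemme~1.2]{EV82}, \cite[Theorem~31.1]{MP19}). Let $q\colon X'\to X$ be a
proper morphism of smooth varieties that is an isomorphism over the complement
of an snc divisor $\Gamma$, and assume
$\Gamma'=q^{-1}(\Gamma)_{\mathrm{red}}$ is snc. Then
\begin{equation}\label{EV}
Rq_*\Omega^k_{X'}(\log\Gamma')=\Omega^k_X(\log\Gamma)\quad\text{for all }k.
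\end{equation}
We need this only for composites of blowups whose centres have normal crossings
with the divisor. Such blowups are algebraic in local coordinates, so
\eqref{EV} holds for them on complex manifolds too.

\begin{proof}
Put $\Gamma_i=\cD_i+Y_i$. Let $\Omega_i$ be relative orientations of the two
families that correspond under $g$. The forms
$\omega_i=d\log t\wedge\Omega_i$ generate $K_{\cY_i}+\Gamma_i$, and
$g^*\omega_1=\omega_2$.

\emph{Step 1: a vector field on $Y_2$.} Choose local coordinates
$(t,z_1,\dots,z_n)$ on $\cY_i$ with $\cD_i=\{z_1\cdots z_k=0\}$. Modulo
$t\cdot T_{\cY_i}(-\log\Gamma_i)$, the field $t\partial_t$ does not depend on
this choice. Contracting it with $\omega_i$ gives a global section
\[
\eta_i\in H^0\big(\Omega^n_{\cY_i}(\log\Gamma_i)/t\big).
\]
Modulo $t$ we have
\begin{equation}\label{eta}
d\log t\wedge\eta_i=\omega_i,\qquad d\log w\wedge\eta_i=0,
\end{equation}
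whenever $w$ is a unit or a local equation of a component of $\cD_i$.

Resolve $g$ by blowups over $t=0$ whose centres have normal crossings with the
total transform of $\Gamma_2$. We get morphisms $q_i\colon\cW\to\cY_i$, and
$\Gamma=q_1^{-1}(\Gamma_1)_{\mathrm{red}}=q_2^{-1}(\Gamma_2)_{\mathrm{red}}$ is
snc. By \eqref{EV},
\[
q_{2*}\big(\Omega^n_{\cW}(\log\Gamma)/t\big)=\Omega^n_{\cY_2}(\log\Gamma_2)/t .
\]
Hence $q_1^*\eta_1=q_2^*\eta'$ for a unique global section $\eta'$ of the right
hand side. Since $d\log t\wedge(\eta'-\eta_2)=0$, the form $\eta'-\eta_2$ is the
contraction of $\omega_2$ with a vector field
\[
\theta\in H^0(Y_2,T_{Y_2}(-\log D_2)).
\]

\emph{Step 2: $\theta=0$.} Let $\cC_i\subset\cY_i$ be corresponding families of
edges, and $\cC\subset\cW$ their common strict transform. The two vertices and
the marking identify each $\cC_i$ with $\bP^1\times\Delta$. In these
coordinates $(z,t)$ the map $\cC_2\dashrightarrow\cC_1$ is the identity.

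Take the iterated residue along the $n-1$ boundary components containing the
edge. On each of $\cY_1$, $\cY_2$, $\cW$ this is an $\cO$-linear map from
logarithmic $n$-forms to logarithmic $1$-forms on the family of edges. It
commutes with $q_i^*$, because it does so for $t\neq0$. Hence
$q_1^*\Res\eta_1=q_2^*\Res\eta'$ on $\cC$, modulo $t$. By the definition of
$\eta_i$ we have $\Res\eta_i=\pm\,d\log z$, with the same sign for $i=1,2$. The
map $\cC\to\cC_2$ is an isomorphism over a general point of the central fibre,
so $\Res(\eta'-\eta_2)=0$. This says that $\theta$ induces the zero vector field
on the edge. By Lemma~\ref{rigid}, $\theta=0$.

\emph{Step 3: conclusion.} Let $y$ be a general point of $Y_2$. Then $g$ is
defined at $y$, and $g^*\eta_1=\eta_2$ there. Suppose that $g(y)$ lies on a
component $\{z_1=0\}$ of $\cD_1$. Then $g^*z_1=t^aw$ near $y$, with $a>0$ and
$w$ a unit. By \eqref{eta}, modulo $t$,
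\[
0=g^*(d\log z_1\wedge\eta_1)=(a\,d\log t+d\log w)\wedge\eta_2=a\,\omega_2,
\]
which is absurd. So $g(y)\notin\cD_1$. The forms $t\omega_1$ and $t\omega_2$
then generate the canonical sheaves at $g(y)$ and $y$, so $g$ is a local
isomorphism at $y$. The same applies to $g^{-1}$. Thus $g$ is an isomorphism in
codimension one.

If two ample classes are matched, they extend to relatively ample line bundles
on the $\cY_i$ that correspond under $g$. By Hartogs' theorem $g$ identifies
their section algebras over $\Delta$, and so $g$ is an isomorphism.
\end{proof}

\begin{corollary}\label{dense}
Let $\cY_1,\cY_2$ be marked families over a ball $B$, and $\mu$ a parallel
transport between their central fibres. Suppose that $\mu_b$ is induced by an
isomorphism of marked pairs for a dense set of $b$. Then, after a base change
$(\Delta,0)\to(B,0)$, there is a map $g$ as in Theorem~\ref{special} that
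induces $\mu$ on the fibres over $\Delta\setminus0$. If $\mu$ satisfies
condition \textup{(1)}, it is induced by an isomorphism of marked pairs.
\end{corollary}

\begin{proof}
Shrink $B$ so that both families are projective. The graphs of the marked
isomorphisms inducing the $\mu_b$ all have the same Hilbert polynomial. They
form a subset $J$ of a relative Hilbert scheme of $\cY_2\times_B\cY_1$, which is
projective over $B$. Being a graph of an isomorphism is a Zariski open
condition, respecting the boundary and the markings is a closed one, and the
action on strata and their Picard groups is locally constant. So the closure
$\bar J$ is analytic, and $J$ is Zariski open in it.

The map $\bar J\to B$ is proper with dense image, hence onto. Choose a disc in
$\bar J$ whose centre lies over $0$ and whose other points lie in $J$. The
corresponding family of subschemes defines $g$. The last assertion follows from
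Theorem~\ref{special}.
\end{proof}

\section{The global Torelli theorem}\label{global}

The induction is carried out for the following marked statement.

\begin{definition}
A parallel transport $\mu$ from $Y_1$ to $Y_2$ is \emph{realizable} if it
satisfies condition (2) and, for all markings $p_1,p_2$ with
$\phi_{Y_2,p_2}\circ\mu=\phi_{Y_1,p_1}$, it is induced by an isomorphism taking
$p_2$ to $p_1$.
\end{definition}

\begin{lemma}\label{unmarked}
A parallel transport $\mu$ is realizable if and only if it is induced by an
isomorphism and $G(Y_1)\to\Hom(N',\Gm)$ is bijective.
\end{lemma}

\begin{proof}
Suppose $\mu$ is realizable. By \eqref{change}, markings as in the definition
exist, so some $f$ induces $\mu$. Replacing $p_1$ by $\lambda p_1$, where
$\lambda\in\Hom(N',\Gm)$, gives another isomorphism $f'$. Then
$f'f^{-1}\in G(Y_1)$ maps to $\lambda$. Conversely, if $f$ induces $\mu$, then
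$f(p_2)$ and $p_1$ differ by an element of $\Hom(N',\Gm)$. Correct $f$ by the
corresponding automorphism.
\end{proof}

\begin{lemma}\label{toric}
Every parallel transport between pairs deformation equivalent to a toric pair
is realizable.
\end{lemma}

\begin{proof}
For a toric pair $T_Y(-\log D)$ is trivial, so $H^1(T_Y(-\log D))=0$. The same
vanishing holds throughout the deformation class. Thus all families are locally
trivial, all the pairs are toric, and every parallel transport is induced by an
isomorphism. The group $N'$ depends only on $U=\Gm^n$. Computed on $(\bP^1)^n$,
it is generated by $n$ elements, since the faces identify parallel edges up to
sign. As $\Gm^n\subset G(Y)$, the injection $G(Y)\to\Hom(N',\Gm)$ is onto.
\end{proof}

We record the strata of a blowup $Y\to X$; they can be read off in local
coordinates. For a toric blowup, each stratum of $Y$ is either the blowup of a
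stratum of $X$ along a disjoint union of strata, or the projectivization of a
sum of line bundles on a stratum of $X$. Its Picard group is generated by
pullbacks and classes of strata. Every stratum of $X$ is the birational image
of a stratum of $Y$. For an interior blowup with centre $Z\subset V$, the strata
of $Y$ are the blowups of the strata $W$ of $X$ along $Z\cap W$. In particular
the edges are unchanged, and a face $S\not\subset V$ is blown up at the points
of $Z$ on its edges.

\begin{lemma}\label{tate}
If $Y\to X$ is a toric blowup, then $Y$ is of Tate type if and only if $X$ is.
If it is an interior blowup with centre $Z\subset V$, then $Y$ is of Tate type
if and only if $X$ is and $H^0(K_{Z\cap V'})=0$ for all strata $V'\subset V$ of
dimension at least two.
\end{lemma}

\begin{proof}
Let $k\ge3$. Blowing up a $k$-fold along a smooth connected centre $T$ of
codimension at least two adds $h^{k-2,0}(T)$ to $h^{k-1,1}$. For a
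$k$-dimensional $\bP^r$-bundle over a stratum $W$, with $r\ge1$, we have
$h^{k-1,1}=h^{k-1,1}(W)+h^{k-2,0}(W)=0$, by \eqref{vanish} and Serre duality.
The toric case follows.

In the interior case only the components of $Z\cap W$ of codimension two in $W$
contribute. They are components of $Z\cap V'$ for strata $V'\subset V$ with
$\dim V'=\dim W-1$. Every $V'\subset V$ arises in this way: to get $W$, omit one
boundary component containing $V$ from those that cut out $V'$.
\end{proof}

\begin{lemma}\label{corner}
Let $\mu$ be a parallel transport from $X_1$ to $X_2$, and $\tilde\mu$ the
induced one between corresponding toric blowups $\pi_i\colon Y_i\to X_i$. Then
$\mu$ satisfies condition \textup{(2)}, or is realizable, if and only if the
same holds for $\tilde\mu$.
\end{lemma}

\begin{proof}
A toric blowup does not change $U$. So it does not change $N'$, and by
Lemma~\ref{hodge} it does not affect condition (2). An isomorphism inducing
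$\mu$ lifts to one inducing $\tilde\mu$, by the description of the strata.
Conversely, an isomorphism inducing $\tilde\mu$ identifies the subgroups
$\pi_i^*\Pic(X_i)$, hence the curves contracted by the $\pi_i$. It therefore
descends to an isomorphism inducing $\mu$. In particular $G(Y_1)\cong G(X_1)$.
Finally, the injection $G(Y_1)\to\Hom(N',\Gm)$ is bijective exactly when the two
groups have the same dimension and the same number of components, and likewise
for $X_1$. Apply Lemma~\ref{unmarked}.
\end{proof}

By a \emph{parallel transport of blowups} we mean one given by families of
pairs $\cX$, each with a smooth family of centres as in
Definition~\ref{blowups}. It induces parallel transports of both the pairs and
their blowups.

\begin{proposition}\label{interior}
Let $Y_i\to X_i$, $i=1,2$, be interior blowups with $Y_i$ of Tate type, related
by a parallel transport of blowups. Let $\mu$ and $\mu_X$ be the induced
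transports of the $Y_i$ and the $X_i$. If $\mu$ satisfies condition
\textup{(2)}, so does $\mu_X$. If in addition $\mu_X$ is realizable, so is
$\mu$.
\end{proposition}

\begin{proof}
Take any markings of the $Y_i$ whose marked period points correspond. They are
also markings of the $X_i$, and $\phi_{X_i,p_i}$ is the restriction of
$\phi_{Y_i,p_i}$ to $P_{X_i}\subset P_{Y_i}$. This proves the first claim. If
$\mu_X$ is realizable, we may identify $X_1=X_2=X$ as marked pairs so that
$\mu_X$ is the identity on the strata and their Picard groups. The two centres
$Z_1,Z_2$ are then divisors in one stratum $V$.

Let $W\subset V$ be a stratum and $T_1$ a connected component of $Z_1\cap W$.
Transport carries $T_1$ to a component $T_2$ of $Z_2\cap W$. We claim that
$T_1=T_2$.

First let $W=C$ be an edge, so that $T_i$ is a point. Choose a face $S\supset C$
not contained in $V$. The corresponding face of $Y_i$ contains an exceptional
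curve $e_i$ over $T_i$, and $\mu(e_1)=e_2$. By \eqref{explicit}, the marked
period of $e_i$ is $(z(p_C)/z(T_i))^{\epsilon(S,C)}$. Hence $T_1=T_2$.

Now let $\dim W\ge2$. Since $\mu_X$ is the identity on $\Pic(W)$, the divisors
$T_i$ are cut out by sections $s_i$ of a single line bundle. By the case of
edges, $s_1$ and $s_2$ have the same zeros on every edge of $W$, and they do not
vanish at the vertices. The union of the edges is connected, so after scaling
$s_1=s_2$ on all edges of $W$. Suppose inductively that $s_1=s_2$ on
$\partial W'$, for a stratum $W'\subset W$ of dimension at least two. Then
$(s_1-s_2)|_{W'}$ lies in the middle term of the exact sequence
\[
H^0(K_{W'})\longrightarrow H^0(K_{W'}+T_1|_{W'})\longrightarrow
H^0(K_{T_1\cap W'}).
\]
The outer terms vanish, by \eqref{vanish} and Lemma~\ref{tate}. So $s_1=s_2$ on
$W'$, and eventually on $W$. This proves the claim.

Taking $W=V$ gives $Z_1=Z_2$, and hence an isomorphism of marked pairs
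$Y_2\to Y_1$. The Picard group of a stratum of $Y_i$ is generated by pullbacks
and by exceptional divisors over components $T_i$ as above. By the claim, the
isomorphism induces $\mu$.
\end{proof}

It remains to see that there are enough blowups in the deformation class. Let
$Y_0\to X_0$ be a toric blowup, an interior blowup, or the identity, and fix an
ample class $A$ on $X_0$. Call a parallel transport from $Y_0$ to $Y$
\emph{good} if it agrees, on the strata and their Picard groups, with a parallel
transport of blowups ending at some $Y\to X$ and taking $A$ to an ample class.

\begin{lemma}\label{persist}
Let $\nu$ be any parallel transport from $Y_0$ to a pair $Y$. Its continuation
$\nu_b$ to the fibre $Y_b$ is good for all $b$ in a dense open subset of
$\Def(Y)$.
\end{lemma}

\begin{proof}
Let $\cY\to B$ be a Kuranishi family. We first show that if one point $b_0\in B$
is good, then so is every point of a dense open subset. Let $Y_{b_0}\to X$ be
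the blowup. Replace $A$ by a multiple that is very ample on $X$ and has
$H^1(X,A)=0$, and extend its pullback to a line bundle $\cL$ on $\cY$. Outside
an analytic subset of $B$ not containing $b_0$, the bundle $\cL_b$ is globally
generated and $H^1(\cL_b)=0$. Over this locus $\cL$ defines a morphism. Let
$\Pi\colon\cY\to\cX$ be its Stein factorization, so that $\cL$ descends to a
relatively ample bundle on $\cX$. Let $\cZ\subset\cX$ be the reduced locus over
which $\Pi$ is not an isomorphism.

By Kodaira's stability theorem (\cite[Theorem~5]{Kd63},
\cite[Theorem~9.1]{H76}), a small deformation of the blowup of a compact
manifold along a submanifold is the blowup of a deformation of that manifold
along a smooth family of submanifolds. So $\Pi$ is such a blowup near $b_0$. The
multiplicity along the centre of the image of a boundary component is an
intersection number, hence locally constant. The snc conditions are open. Thus,
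near $b_0$, $\Pi$ is a family of blowups of pairs of the given kind.

Now impose the following conditions in turn: $\cX$ and $\cZ$ are smooth over the
base; $\Pi$ is the blowup of $\cZ$; the image of the boundary, together with
$\cZ$, satisfies the snc conditions on the fibres. Each fails on an analytic
subset that is proper over the base and does not meet the fibres near $b_0$.
Removing the images of these subsets leaves a connected dense open set
$B'\ni b_0$. As $B$ is simply connected, transport within $B'$ agrees with
transport within $B$. So all points of $B'$ are good.

Finally, follow a path defining $\nu$. Near each of its points, the family is
pulled back from the Kuranishi family of that fibre, which is also a Kuranishi
family for the nearby fibres. By what we have shown, the conclusion of the lemma
is locally constant along the path. It holds at the start, because the identity
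of $Y_0$ is good.
\end{proof}

\begin{proof}[Proof of the global Torelli theorem]
Conditions (1) and (2) are clearly necessary. By Lemma~\ref{unmarked}, the
converse and the torsor statement follow from this property of the deformation
class:
\[
\text{every parallel transport satisfying (1) and (2) is realizable.}\tag{$*$}
\]
Classes of toric pairs have property $(*)$ by Lemma~\ref{toric}. All pairs
occurring in a toric model of a pair of Tate type are of Tate type, by
Lemma~\ref{tate}. So the following two steps complete the proof.

\emph{Going up.} Let $Y_0\to X_0$ be a toric or interior blowup with $Y_0$ of
Tate type, and assume $(*)$ for the class of $X_0$. Let $\mu$ be a transport
from $Y_1$ to $Y_2$ in the class of $Y_0$ satisfying (1) and (2). Take any
markings whose marked period points correspond, and form the marked families
over $B$ of Corollary~\ref{samebase}. Choose a transport $\nu$ from $Y_0$ to
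$Y_1$. By Lemma~\ref{persist}, both $\nu_b$ and $(\mu\nu)_b$ are good for $b$ in
a dense open subset of $B$.

For such $b$, the transport $\mu_b$ comes from a parallel transport of blowups.
The transport of the blown-down pairs satisfies (1), by the definition of good.
It satisfies (2) by Lemma~\ref{corner} or Proposition~\ref{interior}. It is
therefore realizable, and by the same two results so is $\mu_b$. By
Corollary~\ref{dense}, $\mu$ is induced by an isomorphism of marked pairs. Thus
$(*)$ holds for the class of $Y_0$.

\emph{Going down.} Let $Y_0\to X_0$ be a toric blowup, and assume $(*)$ for the
class of $Y_0$. A transport $\mu$ in the class of $X_0$ lifts to a transport
$\tilde\mu$ in the class of $Y_0$. If $\mu$ satisfies (1) with an ample class
$A$, then $\tilde\mu$ satisfies (1) with $mA-E$, where $E$ is the exceptional
divisor and $m\gg0$. Now Lemma~\ref{corner} gives $(*)$ for the class of $X_0$.
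\end{proof}

\section{The weak Torelli theorem}

\begin{proof}[Proof of the weak Torelli theorem]
Suppose $\mu$ satisfies (2). Choose markings whose marked period points
correspond, and apply Corollary~\ref{samebase}. Apply Lemma~\ref{persist} with
$Y_0=X_0=Y_1$ and $\nu=\mu$. It shows that $\mu_b$ satisfies (1) for $b$ in a
dense open subset of $B$. These $\mu_b$ are realizable by $(*)$.
Corollary~\ref{dense} now provides the bimeromorphic map over a disc, and it is
an isomorphism in codimension one by Theorem~\ref{special}.

Conversely, given such a map, the period points correspond over the punctured
disc. By continuity they correspond at the origin.
\end{proof}

The last assertion of Theorem~\ref{torelli} is contained in Lemma~\ref{hodge},
so the theorem is now proved.

\section{Counterexamples in dimension three}\label{examples}

Both examples are interior blowups of a product $S\times\bP^1$, where $S$ is a
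Looijenga pair and the boundary is
$(\partial S\times\bP^1)\cup(S\times\{0,\infty\})$.

\begin{proof}[Proof of Theorem~\ref{sharp}\textup{(a)}]
Let $\ell$ be a side of the coordinate triangle in $\bP^2$. For
$a_1,a_2,a_3\in\ell^\circ=\Gm$, let $S(a_1,a_2,a_3)$ be obtained by blowing up
these points in order, each on the strict transform of $\ell$. Write $e_j$ for
the exceptional classes. As $c$ varies in $\Gm$, the surfaces $S(1,1,c)$ carry a
smooth family of $(-2)$-curves of class $e_1-e_2$. The surfaces $S(c,1,1)$ carry
one of class $e_2-e_3$. These curves miss the boundary. Over $c\ne1$ the two
families, with their curves, are isomorphic.

In each family take the product with $\bP^1$ and blow up the curve in the fibre
over $0$. The fibres at $c=1$ are the blowups $Y_i$ of $S\times\bP^1$ along
$C_i\times0$, where $S=S(1,1,1)$ has exceptional chain $C_1,C_2,e_3$. They have
toric models and $b_3=0$. Let $\mu$ be transport from $c=1$ to a nearby value in
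the first family, and back in the second. Under $\mu$ the weight filtrations on
$H^3(U)$ agree, and so do the Hodge filtrations for $c\ne1$. By continuity the
latter agree at $c=1$. (To have a single family, put $c=1+s(s-1)$ and glue the
first family over $s\ne1$ to the second over $s\neq0$. Then $\mu$ is transport
along $[0,1]$.)

Exactly one boundary component of $Y_i$ is isomorphic to $S$ and has nontrivial
normal bundle, namely $\cO_S(-C_i)$. So an isomorphism of pairs would give an
automorphism of $(S,\partial S)$ taking $C_1$ to $C_2$. But an automorphism of
$(S,\partial S)$ fixes the common class of the two sides of square $1$. Hence it
descends to $\bP^2$, and preserves each curve of the exceptional chain.
\end{proof}

For part (b) we blow up the fibres of an elliptic surface. The surface has a
symmetry that acts on the Hodge structures of the resulting threefolds but not
on the threefolds themselves.

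Let $\bar S$ be the minimal resolution of the toric surface defined by the
triangle with vertices $(0,0),(3,0),(0,2)$. The anticanonical pencil
\[
Z_t:\quad y^2+txy=x^3+1
\]
has six simple base points, at smooth points of the boundary. Blowing them up
gives a Looijenga pair $S$ with a relatively minimal elliptic fibration
$t\colon S\to\bP^1$, and $\partial S$ is the fibre over $\infty$, of type
$I_6$. The discriminant is $-(t^6+432)$, so the other singular fibres are six
irreducible nodal curves. Let $B=\{t\in\bC\mid t^6\ne-432\}$. The surface
$S^\circ$ is simply connected: it contains the torus, and the exceptional curves
over $x=0$ and $y=0$ kill the generators of its fundamental group.

Let $\zeta=e^{2\pi i/6}$. The map $\rho(x,y)=(\zeta^2x,\zeta^3y)$ is an
automorphism of $S$. It preserves $\Omega_S=\pm\,d\log x\wedge d\log y$ and
sends $Z_t$ to $Z_{\zeta t}$. From now on homology has integer coefficients. For
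$t\in B$ put $H_t=H_2(S^\circ,Z_t)$ and $R=H_2(S^\circ)/\bZ[Z_t]$. The group $R$
does not depend on $t$, and there is an exact sequence
\[
0\to R\to H_t\xrightarrow{\ \partial\ }H_1(Z_t)\to0 .
\]

\begin{lemma}\label{monodromy}
Every isomorphism $H_t\to H_{t'}$ that is the identity on $R$ and preserves the
intersection form on $H_1$ is parallel transport along a path in $B$.
\end{lemma}

\begin{proof}
We may take $t=t'=0$. The group $H_0$ has a basis of thimbles
$\sigma_k=\rho^k\sigma_0$, $0\le k\le5$, over the segments from $0$ to the
critical values. The cycles $v_k=\partial\sigma_k$ generate $H_1(Z_0)$, which
$\rho$ makes into a free $\bZ[\zeta]$-module of rank one. So $v_0$ generates
this module. Hence each $v_k$ is primitive, and $v_0,v_1$ is a basis over $\bZ$.

Use $\sigma_0,\sigma_1$ to split $H_0=R\oplus H_1(Z_0)$, and write
$\sigma_k=r_k+v_k$. The $r_k$ generate $R$. By the Picard--Lefschetz formula,
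the monodromy group is generated by the maps
$T_k(c)=c+\langle\partial c,v_k\rangle\sigma_k$. The maps $T_0,T_1$ generate
$\mathrm{SL}_2(\bZ)$, acting on the second summand. Composing $T_k$ with the
inverse of the transvection in $v_k$ gives
$c\mapsto c+\langle\partial c,v_k\rangle r_k$. The conjugates of these maps
under $\mathrm{SL}_2(\bZ)$ generate $\Hom(H_1(Z_0),R)$. So the monodromy group
is all of $\Hom(H_1(Z_0),R)\rtimes\mathrm{SL}_2(\bZ)$.
\end{proof}

Let $K\subset H_2(S^\circ)$ be the kernel of $c\mapsto\int_c\Omega_S$. It
contains $\rho c-c$ for every $c$. Let $F$ be the class of a fibre. Fix a
section $B_0$ of the fibration, meeting $\partial S$ at $p$.

\begin{lemma}\label{sections}
The image $\beta\in\Pic(S)$ of an element of $K$ has the form $B'-B_0-kF$, where
$k\in\bZ$ and $B'$ is a section through $p$.
\end{lemma}

\begin{proof}
By Lemma~\ref{hodge}, $\beta$ is trivial on $\partial S$. Since $\beta^2$ is
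even, we can choose $k$ so that $M=B_0+\beta+kF$ has square $-1$. As
$M\cdot F=1$, Riemann--Roch shows that $M\sim B'+\Theta$, with $B'$ a section
and $\Theta$ effective and vertical. From $B'^2=-1$ we get
$\Theta^2=2M\cdot\Theta$. The left side is at most $0$. The right side is at
least $0$, because $M$ and $B_0$ have the same degree on every fibre component.
So $\Theta$ is a sum of fibres with $M\cdot\Theta=0$, that is, $\Theta=0$.
Finally $M|_{\partial S}=\cO(p)$, so $p\in B'$.
\end{proof}

\begin{construction}
Let $B_0,\dots,B_r$ be the distinct sections obtained from
Lemma~\ref{sections} for a finite set of generators of $K$, including $B_0$. We
have $H^0(T_S(-\log\partial S))=H^0(\Omega^1_S(\log\partial S))=0$, so the group
of automorphisms of $S$ preserving $\partial S$ is countable. Choose very
general points $q_1,q_2$ on two adjacent components of $\partial S$. Then
$p,q_1,q_2$ lie in distinct orbits of this group, and an element fixing $q_j$
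fixes the component through $q_j$ pointwise. Let $\tS$ be the interior blowup
of $S$ at $p,q_1,q_2$. The strict transforms $\tilde B_j$ lie in $\tS^\circ$,
which contains $S^\circ$.

Let $X$ be obtained from $\tS\times\bP^1$ by blowing up the curves $\tilde B_j$
in turn, each in the strict transform of $\tS\times\infty$. For $t\in B$, let
$Y_t$ be the blowup of $X$ along $Z_t\times0$.
\end{construction}

The $Y_t$ form a family of pairs over $B$. Each is obtained from
$\bar S\times\bP^1$ by interior blowups, and $b_3(Y_t)=2$. Every transport in
this family satisfies (1), with the class $mA-E$, where $A$ is ample on $X$, $E$
is the last exceptional divisor, and $m\gg0$.

\begin{proposition}\label{same}
For each $t\in B$ there is a path from $t$ to $\zeta t$ along which parallel
transport is an isomorphism of mixed Hodge structures on $H^3(U,\bZ)$.
\end{proposition}

\begin{proof}
We work dually, with $H_3$. Define $\tau\colon H_2(\tS^\circ)\to H_3(X^\circ)$
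by $c\mapsto c\times S^1$. The strict transform of $\tilde B_j\times\bP^1$ in
$X$ is disjoint from that of $\tS\times\infty$. So its part over $|z|\ge1$,
where $z$ is the coordinate on $\bP^1$, is a chain in $X^\circ$ with boundary
$\pm\tilde B_j\times S^1$. Thus $\tau(\tilde B_j)=0$.

A class in $H_2(\tS^\circ)=H^2_c(\tS^\circ)$ is determined by its image in
$\Pic(\tS)$ and its period, since the kernel of the map to $\Pic(\tS)$ is
$\bZ\gamma$. By Lemma~\ref{sections}, the image of $K$ in $H_2(\tS^\circ)$
therefore lies in the span of the $[\tilde B_j]$ and $[Z_t]$. Put
$Q=H_3(X^\circ)/\bZ\,\tau(Z_t)$. We conclude that the induced map
$\tau\colon R\to Q$ satisfies
\begin{equation}\label{invariant}
\tau\circ\rho=\tau .
\end{equation}

The complement of $X^\circ$ in $U_t$ is $E\cap U_t$, an $\bA^1$-bundle over
$Z_t$. The strict transform $T_t\cong Z_t\times\bA^1$ of
$Z_t\times\{z\neq\infty\}$ lies in $U_t$ and meets $E$ transversally along a
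section. So the Gysin sequence gives an exact sequence
\[
0\to Q\to H_3(U_t)\to H_1(Z_t).
\]
For $c\in H_t$, consider $c\times S^1\in H_3(U_t,T_t)$. Its boundary in
$H_2(T_t)$ is zero, and $H_3(T_t)=0$. Hence it comes from a unique class
$\tau_t(c)\in H_3(U_t)$. By the K\"unneth formula and functoriality,
$\tau_t\colon H_t(1)\to H_3(U_t)$ is a morphism of mixed Hodge structures. It
commutes with parallel transport and restricts to $\tau$ on $R$. The class
$\tau_t(c)$ is represented by $c\times S^1$ capped off with
$\partial c\times\{|z|\le1\}\subset T_t$, so its image in $H_1(Z_t)$ is
$\pm\partial c$. It follows that, as mixed Hodge structures,
\[
H_3(U_t)=\big(Q\oplus H_t(1)\big)\big/\{(\tau r,-r)\mid r\in R\}.
\]
By \eqref{invariant}, $(\mathrm{id}_Q,\rho)$ defines an isomorphism of mixed
Hodge structures $\Psi\colon H_3(U_t)\to H_3(U_{\zeta t})$.

Choose a complement $H'$ to $R$ in $H_t$. By Lemma~\ref{monodromy} there is a
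path whose transport $H_t\to H_{\zeta t}$ is the identity on $R$ and equals
$\rho$ on $H'$. Transport along this path agrees with $\Psi$ on $Q$ and on $H'$,
and these generate $H_3(U_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}\textup{(b)}]
By Proposition~\ref{same}, it suffices to show that $t=t'$ whenever there is a
map $f\colon Y_t\dashrightarrow Y_{t'}$ that is an isomorphism in codimension
one and respects the boundaries. Such an $f$ identifies the spaces of
logarithmic vector fields. These fields descend to $\tS\times\bP^1$, so they are
the multiples of $z\partial_z$. Therefore $f$ preserves the subfield $\bC(\tS)$
killed by $z\partial_z$, and induces a birational self-map $h$ of $\tS$.

The fibres of $Y_t\to\tS$ are curves. So the prime divisors of $Y_t$ that do not
dominate $\tS$ map onto curves, and every curve on $\tS$ occurs in this way.
Thus $h$ permutes the valuations defined by curves on $\tS$, and is an
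automorphism. It preserves $\partial\tS$. It takes $Z_t$ to $Z_{t'}$, since
$Z_t$ is the only curve of genus one that is the image of two prime divisors of
$Y_t$.

Hence $h$ preserves the elliptic fibration and descends to its relatively
minimal model $S$, where it permutes $p,q_1,q_2$. By the choice of these points,
$h$ fixes two adjacent components of $\partial S$ pointwise. It then acts
trivially on the tangent space at their common node, where $1/t$ is the product
of two local coordinates. So $h$ acts on the base by a translation. It permutes
the six critical values, so this translation is zero, and $t'=t$.
\end{proof}

\begin{thebibliography}{GHKb}

\bibitem[BR75]{BR75} D.~Burns, M.~Rapoport, \emph{On the Torelli problem for
K\"ahlerian K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{8} (1975).

\bibitem[EV82]{EV82} H.~Esnault, E.~Viehweg, \emph{Rev\^etements cycliques},
Algebraic threefolds (Varenna, 1981), Lecture Notes in Math. \textbf{947},
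Springer, 1982.

\bibitem[F15]{F15} R.~Friedman, \emph{On the geometry of anticanonical pairs},
arXiv:1502.02560.

\bibitem[GS96]{GS96} H.~Gillet, C.~Soul\'e, \emph{Descent, motives and
$K$-theory}, J. Reine Angew. Math. \textbf{478} (1996).

\bibitem[GHK]{GHK} M.~Gross, P.~Hacking, S.~Keel, \emph{Moduli of surfaces with
an anti-canonical cycle}, Compos. Math. \textbf{151} (2015), arXiv:1211.6367.

\bibitem[GHKb]{GHKb} M.~Gross, P.~Hacking, S.~Keel, \emph{Birational geometry of
cluster algebras}, Algebr. Geom. \textbf{2} (2015).

\bibitem[H76]{H76} E.~Horikawa, \emph{On deformations of holomorphic maps III},
Math. Ann. \textbf{222} (1976).

\bibitem[I15]{I15} D.~Iacono, \emph{Deformations and obstructions of pairs
$(X,D)$}, Int. Math. Res. Not. (2015).

\bibitem[Kd63]{Kd63} K.~Kodaira, \emph{On stability of compact submanifolds of
complex manifolds}, Amer. J. Math. \textbf{85} (1963).

\bibitem[K13]{K13} J.~Koll\'ar, \emph{Singularities of the minimal model
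program}, Cambridge University Press, 2013.

\bibitem[KX16]{KX16} J.~Koll\'ar, C.~Xu, \emph{The dual complex of Calabi--Yau
pairs}, Invent. Math. \textbf{205} (2016).

\bibitem[L81]{L81} E.~Looijenga, \emph{Rational surfaces with an anti-canonical
cycle}, Ann. of Math. \textbf{114} (1981).

\bibitem[Lu]{Lu} W.~Lutz, \emph{A generic Torelli theorem for certain log
Calabi--Yau threefolds}, arXiv:2412.06925.

\bibitem[Ma11]{Ma11} E.~Markman, \emph{A survey of Torelli and monodromy results
for holomorphic-symplectic varieties}, Complex and differential geometry,
Springer Proc. Math. \textbf{8}, 2011.

\bibitem[MM64]{MM64} T.~Matsusaka, D.~Mumford, \emph{Two fundamental theorems on
deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964).

\bibitem[MP19]{MP19} M.~Musta\c t\u a, M.~Popa, \emph{Hodge ideals}, Mem. Amer.
Math. Soc. \textbf{262} (2019).

\bibitem[V13]{V13} M.~Verbitsky, \emph{Mapping class group and a global Torelli
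theorem for hyperk\"ahler manifolds}, Duke Math. J. \textbf{162} (2013).

\end{thebibliography}

\end{document}
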